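\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tor}{Tor}
\def\NN{{\mathbb N}} \def\ZZ{{\mathbb Z}} \def\QQ{{\mathbb Q}} \def\RR{{\mathbb R}}
\def\ab{{\mathbf a}} \def\bb{{\mathbf b}} \def\eb{{\mathbf e}} \def\fb{{\mathbf f}}
\def\gb{{\mathbf g}} \def\hb{{\mathbf h}} \def\mb{{\mathbf m}} \def\nb{{\mathbf n}}
\def\pb{{\mathbf p}} \def\qb{{\mathbf q}} \def\rb{{\mathbf r}} \def\sv{{\mathbf s}}
\def\tb{{\mathbf t}} \def\ub{{\mathbf u}} \def\vb{{\mathbf v}} \def\wb{{\mathbf w}}
\def\xb{{\mathbf x}} \def\yb{{\mathbf y}} \def\zb{{\mathbf z}}
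\def\Acal{{\mathcal A}} \def\Fcal{{\mathcal F}}

\title{The Eisenbud-Goto bound for simplicial toric ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reverse lexicographic Gr\"obner basis of every simplicial toric ideal is shown to
satisfy the Eisenbud-Goto bound, as conjectured by Hellus, Hoa and St\"uckrad. The same
bound is proved for the Castelnuovo-Mumford regularity whenever the multiplicity exceeds
an absolute constant. Up to cones, this leaves only finitely many simplicial semigroups
for which the Eisenbud-Goto conjecture could fail.
\end{abstract}

\section*{Introduction}

Let $I$ be a homogeneous prime ideal without linear forms in a polynomial ring $R$. Two
basic invariants of $I$ are its Castelnuovo-Mumford regularity $\reg(I)$ and the largest
degree in its reduced Gr\"obner basis. For the reverse lexicographic order in generic
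coordinates, the first bounds the second \cite{BS}. Eisenbud and Goto \cite{EG}
conjectured that $\reg(I)$ is at most $\deg(R/I)-\codim(R/I)+1$. This {\it Eisenbud-Goto
bound} fails for general primes \cite{MP}. For toric ideals it is open, and the known
estimates are far weaker (see \cite{CH}).

This paper deals with the toric ideal $I$ of a homogeneous simplicial affine semigroup $S$
over an arbitrary field $K$. Generic coordinates destroy the binomial structure of $I$, so
one wants bounds in the given variables. Hellus, Hoa and St\"uckrad \cite{HHS} proved that
the reverse lexicographic Gr\"obner basis has degree at most
$\max\{2,\ 2(\deg K[S]-\codim K[S])-1\}$. They asked whether the Eisenbud-Goto bound can
be reached, and in the published version of their paper the question takes the following
form.

\smallskip
{\bf Conjecture} (\cite{HHS}): {\it In the natural coordinates, the reverse lexicographic
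initial ideal of $I$ is generated in degrees at most $\deg K[S]-\codim K[S]+1$.}
\smallskip

The conjecture is known in codimension two \cite{PS}. In \cite{HHS} it was verified for
curves, Buchsbaum rings, isolated singularities and two further families. Recently Hanyu
\cite{Ha} obtained it under a condition on the structure of $K[S]$ over its Noether
normalization. He also showed that the degree of the Gr\"obner basis can exceed $\reg(I)$,
so the conjecture does not reduce to the one of Eisenbud and Goto. The latter is known for
simplicial $S$ in the case of curves \cite{GLP, N2}, codimension two \cite{PS}, isolated
singularities \cite{HH}, seminormal rings \cite{N1} and some other classes
\cite{GGG, HS, N2}.

In Section \ref{A} we prove the above conjecture in full, for a class of term orders
containing all those allowed in \cite{HHS} (Theorem \ref{A1}). The bound is attained for
every multiplicity and codimension. In Section \ref{B} we prove the Eisenbud-Goto
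conjecture itself for all simplicial $S$ whose multiplicity exceeds an absolute constant
(Theorem \ref{B1}). There is no hypothesis on the dimension, the codimension, the
singularities or the field. We do not compute the constant, and the regularity bound stays
open for the semigroups below it, which are finite in number up to cones.

Both proofs count residue classes in a group of order $\deg K[S]$. This method goes back
to Hoa and St\"uckrad \cite{HS}, who used it to bound the reduction number. The idea of
following two chains of partial sums, and of paying for their common classes with the
coordinatewise minimum of their ends, is due to Nitsche \cite{N2}. The new points in
Section \ref{A} are a reduction to the case where one chain consists of the multiples of a
single generator, and an averaging argument which then allows the chains to cross
arbitrarily. In Section \ref{B} we show that a syzygy of large degree is asymptotically
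governed by at most two chains.

\smallskip
{\it Notation}: Vectors are printed in bold and their coordinates in ordinary type. They
are compared coordinatewise, and $\wedge$, $\vee$ stand for the coordinatewise minimum and
maximum. We put $|\zb|=\sum|z_i|$. The fractional part of a real number $x$ is $\{x\}$.

\section{Degree bound}\label{A}

A homogeneous simplicial affine semigroup $S$ can be realized in $\QQ^d$ with generating
set
$$\Acal=\{\eb_1,\dots,\eb_d,\ab_1,\dots,\ab_c\},$$
where the $\eb_j$ are the unit vectors and the $\ab_i$ are distinct points of $[0,1)^d$
with $|\ab_i|=1$. (These are the vectors of \cite{HHS} divided by their common coordinate
sum.) We assume $c\ge1$. The toric ideal $I_\Acal$ is the kernel of the map
$$K[\xb,\yb]=K[x_1,\dots,x_c,y_1,\dots,y_d]\to K[S]$$
which sends $x_i$ and $y_j$ to the monomials with exponents $\ab_i$ and $\eb_j$. All
variables have degree one. We have $\codim K[S]=c$, and we write $e=\deg K[S]$.

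We consider term orders with the following property:
\begin{itemize}
\item[($\dagger$)] {\it Each monomial of $K[\xb]$ is greater than each monomial of the
same degree which is divisible by some $y_j$.}
\end{itemize}
It holds for the reverse lexicographic order with $x_1>\dots>x_c>y_1>\dots>y_d$, and for
every order that first compares the degrees in $\xb$. These are the two kinds of orders
used in \cite{HHS}.

\begin{Theorem}\label{A1}
For every term order satisfying $(\dagger)$, the reduced Gr\"obner basis of $I_\Acal$ has
degree at most $\deg K[S]-\codim K[S]+1$. In particular, $I_\Acal$ is generated in degrees
not exceeding this number.
\end{Theorem}

We need some terminology. For $\zb\in\RR^c$ let $A\zb=\sum z_i\ab_i$, and let $A_j\zb$ be
the $j$-th coordinate of $A\zb$. Then $|A\zb|\le|\zb|$, with equality if $\zb\ge0$. An
element $\mb\in\NN^c$ is a {\it word} of {\it length} $|\mb|$, and a word of length one is
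a {\it letter}. The words $\wb\le\mb$ are the {\it subwords} of $\mb$. A {\it path} to
$\mb$ is a chain of words $0=\wb_0\le\wb_1\le\dots\le\wb_k=\mb$ with $|\wb_\nu|=\nu$. We
call $\mb$ {\it reduced} if $A\mb-\eb_j\notin S$ for all $j$.

For $\zb,\zb'\in\ZZ^c$ we write $\zb\equiv\zb'$ if $A\zb-A\zb'\in\ZZ^d$. The congruence
classes form a group $G\cong\ZZ\Acal/\ZZ^d$. Its order is the rank of $K[S]$ over $K[\yb]$,
which is $e$. The zero word and the letters lie in $c+1$ different classes. The remaining
classes will be called {\it gaps}. Their number is
$$N=e-c-1,$$
so the Eisenbud-Goto bound equals $N+2$. The first part of the next lemma is known
\cite{HS, N2}.

\begin{Lemma}\label{A2}
Let $\mb$ be a reduced word of length $k\ge1$.
\begin{itemize}
\item[{\rm (i)}] Every subword is reduced, and every subword of length at least two lies
in a gap. Two different comparable subwords are incongruent. In particular, $k\le N+1$.
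\item[{\rm (ii)}] Let $\ub_1,\dots,\ub_t$ be different letters of $\mb$, and let
$\wb_0,\dots,\wb_{k-t}$ be a path to $\mb-\sum\ub_i$. Then the words $\ub_i+\wb_\nu$ are
pairwise incongruent.
\item[{\rm (iii)}] If $\mb$ has $t$ different letters, then $tk\le4e$. If $t\ge2$, then
$2k-3\le N$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) It is clear that subwords are reduced. Suppose that a subword $\wb$ is congruent to
$\vb$, where $\vb$ is zero or a letter and $|\wb|>|\vb|$. Then $A\wb-A\vb$ is an integer
vector with entries greater than $-1$ and positive sum. So it lies in
$\NN^d\setminus\{0\}$, which is impossible as $\wb$ is reduced. This proves the assertions
on subwords, and a path to $\mb$ therefore meets $k-1$ different gaps.

(ii) A congruence $\ub_i+\wb_\nu\equiv\ub_{i'}+\wb_{\nu'}$ with $\nu\le\nu'$ makes the
subword $\ub_{i'}+\wb_{\nu'}-\wb_\nu$ congruent to $\ub_i$. By (i), $\nu=\nu'$, and then
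$i=i'$.

(iii) Using $t'=\lceil t/2\rceil$ of the letters in (ii), we get
$e\ge t'(k-t'+1)\ge tk/4$. Using two letters and $\nu\ge1$, we get $2(k-2)$ gaps, and the
class of $\mb$ is a further one.
\end{proof}

We shall also use that, for words $\mb$ and $\pb$,
\begin{equation}\label{EA1}
\mb\equiv\pb\not\equiv0\quad\Longrightarrow\quad |A\mb\wedge A\pb|\ge1 .
\end{equation}
Indeed, $A\mb\wedge A\pb$ is nonnegative and differs from $A\mb$ by an integer vector. So
it is nonzero, and its coordinate sum is an integer.

\begin{proof}[Proof of Theorem \ref{A1}]
Let $b=\xb^\mb\yb^\nb-\xb^\pb\yb^\qb$ belong to the reduced Gr\"obner basis, with initial
term $\xb^\mb\yb^\nb$. The two terms are coprime. Neither the second term nor a proper
divisor of the first lies in $\ini(I_\Acal)$. By ($\dagger$), $\xb^\wb\in\ini(I_\Acal)$
whenever $\wb$ is not reduced.

If $\nb=0$, then the proper subwords of $\mb$ are reduced, and Lemma \ref{A2}(i) gives
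$\deg b\le N+2$. Let $\nb\ne0$. Then $\mb$ and $\pb$ are reduced, and $\qb\neq0$ by
($\dagger$). Since $A\mb+\nb=A\pb+\qb$ and $\nb,\qb$ have disjoint supports, the words
$\mb,\pb$ are nonzero and congruent, and
\begin{equation}\label{EA2}
\hb:=A\mb\wedge A\pb=A\pb-\nb=A\mb-\qb,\qquad \deg b=|\mb|+|\pb|-|\hb| .
\end{equation}
By (\ref{EA1}), $|\hb|\ge1$. If each of $\mb,\pb$ has at least two different letters, then
$|\mb|+|\pb|\le N+3$ by Lemma \ref{A2}(iii), so again $\deg b\le N+2$.

For the remaining case we transfer the term order to $\ZZ^c$. Write $\zb\succ0$ if the
Laurent monomial $\xb^{e\zb}\yb^{-eA\zb}$ is greater than $1$. This defines a total order
compatible with addition, in which nonzero words are positive by ($\dagger$). Two monomials
with the same image in $K[S]$ compare as their $\xb$-exponents do. We claim:
\begin{equation}\label{EA3}
\parbox{0.85\textwidth}{\it If a word $\wb$ shares a letter with each of $\mb$ and $\pb$,
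and $A\mb+\nb-A\wb\in\NN^d$, then $\wb\succ\mb$ and $\wb\succ\pb$.}
\end{equation}
Indeed, $\wb\neq\mb$, and $\xb^\mb\yb^\nb-\xb^\wb\yb^{A\mb+\nb-A\wb}\in I_\Acal$. If
$\wb\prec\mb$, then cancelling a common variable puts a proper divisor of $\xb^\mb\yb^\nb$
in $\ini(I_\Acal)$. Hence $\wb\succ\mb\succ\pb$.

From now on we only use (\ref{EA2}), (\ref{EA3}) and the fact that $\mb,\pb$ are reduced.
These are symmetric in the two terms of $b$. So we may assume that $\mb=k\ub$ for a letter
$\ub$. Put $\ab=A\ub$ and $l=|\pb|$.

Take any path to $\pb$, and mark those of its members which are congruent to one of
$0,\ub,\dots,k\ub$. Both ends are marked. The differences of consecutive marked members cut
$\pb$ into a sum of $C$ nonzero words, which we call {\it pieces}. If a piece $\tb$ leads
from the class of $\nu\ub$ to the class of $\nu'\ub$, where $0\le\nu,\nu'\le k$, we put
$i(\tb)=\nu'-\nu$. Then
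$$\tb\equiv i(\tb)\ub,\qquad i(\tb)\neq0,\qquad \sum_\tb i(\tb)=k .$$
The $l-C$ unmarked members lie in different classes, and all but at most one of these are
gaps. Adding the gaps $2\ub,\dots,k\ub$, we obtain $N\ge k+l-C-2$. By (\ref{EA2}), the
theorem will follow from
\begin{equation}\label{EA4}
C\le|\hb| .
\end{equation}
For $C=1$ this is known. Let $C\ge2$. Then $i(\tb)<k$ for all pieces, because only the ends
of the path are congruent to $0$ or $k\ub$.

Call a piece {\it rising} or {\it falling} according to the sign of $i(\tb)$. A rising
piece has {\it type} $0$ if $A\tb\le i(\tb)\ab+\nb$. For any other rising piece we choose
an index $j\in\{1,\dots,d\}$ with
\begin{equation}\label{EA5}
A_j\tb\ge i(\tb)a_j+n_j+1
\end{equation}
and call it the type of $\tb$. Such an index exists since $A\tb-i(\tb)\ab\in\ZZ^d$. For
$0\le j\le d$, let $C_j$ be the number of pieces of type $j$, and let $R_j$ be the sum of
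their values $i(\tb)$. Let $C^-$ be the number of falling pieces, $\rb$ their sum, and $F$
the sum of their values $|i(\tb)|$.

We first show that $R_0<k$. Let $\tb_1,\dots,\tb_\nu$ be the pieces of type $0$, where we
may assume $\nu\geq1$, and put $i_\mu=i(\tb_\mu)$. Applying (\ref{EA3}) to
$(k-i_\mu)\ub+\tb_\mu$, we get $\tb_\mu\succ i_\mu\ub$ and
$(k-i_\mu)\ub\succ\pb-\tb_\mu$. Therefore
$$(k-i_1)\ub\succ\pb-\tb_1\succeq\tb_2+\dots+\tb_\nu\succeq(i_2+\dots+i_\nu)\ub,$$
which means $R_0<k$. Consequently
$$R:=R_1+\dots+R_d=k+F-R_0>F .$$

Let $\fb=\sum_\mu(A\tb_\mu\wedge i_\mu\ab)$. Then $|\fb|\ge C_0$ by (\ref{EA1}). Moreover
$\fb\le A\pb$ and $\fb\le R_0\ab\le k\ab$, so $\fb\le\hb$. We claim that
\begin{equation}\label{EA6}
h_j\ge f_j+C_j+\frac{R_j}{R}\,C^-\qquad(1\le j\le d).
\end{equation}
This is clear if $C_j=0$. If $C_j\ge1$, we add up the $j$-th coordinates of the pieces of
types $0$ and $j$ and of the falling pieces. By (\ref{EA5}) this gives
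$$h_j=A_j\pb-n_j\ge f_j+C_j+R_ja_j+A_j\rb .$$
In particular $h_j>0$, and so $a_j>0$ because $\hb\le k\ab$. Hence, for every falling piece
$\tb$, the integer $A_j\tb+|i(\tb)|a_j$ is positive. Thus $A_j\rb+Fa_j\ge C^-$, and
$$R_ja_j+A_j\rb\ge\frac{R_j}{R}(Ra_j+A_j\rb)\ge\frac{R_j}{R}\,C^- .$$
This proves (\ref{EA6}). Summation over $j$ yields
$|\hb|\ge C_0+C_1+\dots+C_d+C^-=C$, which is (\ref{EA4}).
\end{proof}

An inequality of the form (\ref{EA4}) was proposed by Nitsche \cite[Section 2]{N2}. He
proved it for paths without crossings, which here means without falling pieces, and in
certain cases with $d=2$.

A standard family of monomial curves shows that Theorem \ref{A1} cannot be improved.

\begin{Example}\label{A3}
Let $2\le c<e$ and $d=2$, and let the second coordinates of $\ab_1,\dots,\ab_c$ be
$$\frac1e,\ \frac{e-c+1}{e},\ \frac{e-c+2}{e},\ \dots,\ \frac{e-1}{e}.$$
The multiplicity is $e$. For $k\le e-c$, no other monomial has the same image as $x_1^k$,
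while $x_1^{e-c+1}-x_2y_1^{e-c}\in I_\Acal$. So every generating set of $I_\Acal$ has degree
at least $e-c+1$. For $c=1$ the ideal is principal of degree $e$, and equality holds as
well.
\end{Example}

\begin{Remark}\label{A4}
Some condition on the term order is necessary. For $e=4$ and $c=2$ in Example \ref{A3}, the
lexicographic Gr\"obner basis contains $x_2^4-y_1y_2^3$, whereas $e-c+1=3$ (see
\cite{HHS}).
\end{Remark}

\section{Regularity bound}\label{B}

We now turn to the higher syzygies.

\begin{Theorem}\label{B1}
There is an absolute constant $e_0$ such that
$$\reg(I_\Acal)\le\deg K[S]-\codim K[S]+1$$
for every field $K$ and every homogeneous simplicial affine semigroup $S$ with
$\deg K[S]\ge e_0$.
\end{Theorem}

If the $j$-th coordinate of every $\ab_i$ vanishes, then $K[S]$ is a polynomial ring in
$y_j$ over a smaller simplicial semigroup ring, that is, the variety is a cone. Deleting
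this coordinate changes none of the invariants in the theorem. For $d=2$ the inequality
holds without any restriction on $e$, by \cite{GLP} (see also \cite{N2}). So in the proof
we assume that $d\ge3$ and that all the characters
$$\chi_j:G\to\QQ/\ZZ,\qquad \zb\mapsto A_j\zb \bmod\ZZ,$$
are nonzero. ``Large'' will mean larger than an absolute constant.

\begin{Lemma}\label{B2}
If $e$ is large, then at least $e/16$ gaps lie outside any given proper subgroup $H$ of $G$.
In particular, $N\ge e/16$.
\end{Lemma}

\begin{proof}
Let the weight of $\gamma\in G$ be the number of $j$ with $\chi_j(\gamma)\ne0$. If letters
$\ub,\vb$ satisfy $\ub+\vb\equiv0$, then $A(\ub+\vb)\in\NN^d$ has coordinate sum two, so
$\ub$ has weight at most two. Hence, if $\gamma$ has weight at least three, then $\gamma$ or
$-\gamma$ is a gap. It is therefore enough to find $e/8$ such elements outside $H$.

Two proper subgroups $H,H'$ miss at least $(e-\sharp H)(e-\sharp H')/e\ge e/4$ elements.
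Taking $H'=\ker\chi_j$, we see that the weights of the elements outside $H$ add up to at
least $de/4$. If $d\ge16$, the elements of weight at most two contribute at most
$2e\le de/8$, and the assertion follows. Let $d\le15$. As $\sum\chi_j=0$, any $d-1$ of the
characters have trivial common kernel. So two of them, say $\chi_1$ and $\chi_2$, have order
at least $e^{1/14}$. Their kernels together contain at most $2e^{13/14}\le e/8$ of the
elements outside $H\cup\ker\chi_3$, and the others have weight at least three.
\end{proof}

For $\sv\in S$ consider the simplicial complex
$$\Gamma_\sv=\Big\{F\subseteq\{1,\dots,d\}\ \Big|\ \sv-\sum_{j\in F}\eb_j\in S\Big\}.$$
The Koszul complex on $\yb$ gives
$\Tor_i^{K[\yb]}(K[S],K)_\sv\cong\widetilde H_{i-1}(\Gamma_\sv;K)$. Since $K[S]$ is finite
over $K[\yb]$, the number $\reg K[S]=\reg(I_\Acal)-1$ is the maximum of $|\sv|-i$ over all
$\sv,i$ for which this group is nonzero. For $i=0$ we then have $\sv=A\mb$ with $\mb$
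reduced, and $|\sv|\le N+1$. As cones are acyclic, Theorem \ref{B1} is a consequence of the
following statement.

\begin{Proposition}\label{B3}
Let $e$ be large and $\sv\in S$. If $\Gamma_\sv$ is not a cone, then $|\sv|\le N+2$.
\end{Proposition}

Fix $\sv\in S$ such that $\Gamma_\sv$ is not a cone. A {\it solution} is a word $\mb$ with
$\sv-A\mb\in\NN^d$. For a solution we put $T(\mb)=\{j\mid A_j\mb=s_j\}$. The facets of
$\Gamma_\sv$ are the complements of the inclusion-minimal sets $T(\mb)$. For each of these
minimal sets choose one shortest solution realizing it, and let $\Fcal$ be the family of the
chosen words. No index lies in all facets, so
\begin{equation}\label{EB1}
\bigcup_{\mb\in\Fcal}T(\mb)=\{1,\dots,d\}.
\end{equation}
In particular, no solution $\wb$ has $T(\wb)=\emptyset$. The choice of $\Fcal$ also gives:
\begin{equation}\label{EB2}
\parbox{0.85\textwidth}{\it Let $\mb\in\Fcal$, and let $\wb\equiv\mb$ be a word such that,
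for each $j$, $A_j\wb\le A_j\mb$ or $A_j\wb<s_j$. Then $T(\wb)=T(\mb)$ and
$|\wb|\ge|\mb|$.}
\end{equation}
It follows that the words in $\Fcal$ are reduced.

For $L\ge2$ let $U_L$ be the set of letters which occur at least $e/L$ times in some word of
$\Fcal$. A letter $\ub\in U_L$ has order greater than $e/L$ in $G$, and
\begin{equation}\label{EB3}
A\ub\le(L/e)\,\sv .
\end{equation}
The next two lemmas say that these letters are tied together by short relations.

\begin{Lemma}\label{B4}
Let $\ub\in U_L$, and let $\tb$ be a word with $|\tb|\le L$ and $A\tb\le(L/e)\sv$. Then
$\beta\tb\equiv i\ub$ for some integers $\beta,i$ with $1\le\beta\le L^{14}$ and
$|i|\le L^{14}$.
\end{Lemma}

\begin{proof}
We may assume $e>L^{14}$, since $e\tb\equiv0$.

Suppose first that $A_j\ub>0$ and $s_j\le16L^2$ for some $j$. The integers
$\kappa=eA_j\ub\geq1$ and $\kappa'=eA_j\tb$ are at most $16L^3$, and the class of
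$\kappa\tb-\kappa'\ub$ lies in $\ker\chi_j$. The image of $\chi_j$ has order at least
$1/A_j\ub$, so the kernel has order at most $\kappa$. Multiplying by this order we get a
relation with coefficients at most $256L^6\le L^{14}$.

Now assume that $A_j\ub=0$ whenever $s_j\le16L^2$. Let $\ub$ occur $k\ge e/L$ times in
$\mb\in\Fcal$, and let $\iota\le L$ be the index of $\langle\ub\rangle$ in $G$. The class of
$\iota\tb$ lies in the cyclic group $\langle\ub\rangle$. By Dirichlet's approximation
theorem, there is a relation
$$\beta\tb\equiv i\ub\quad\text{with}\quad 1\le\beta\le4L\iota\le4L^2,\qquad
|i|\le e/(4L)\le k/4 .$$
We show that $|i|\le32L^4$. Assume the contrary.

Let $\rb$ be obtained from $\mb$ by deleting $\ub$ and reducing all other multiplicities
modulo $\iota$. By Lemma \ref{A2}(iii), $\mb$ has at most $4L$ different letters, so
$|\rb|\le4L^2$. The class of $\mb-\rb$ lies in $\langle\ub\rangle$. Division with remainder
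therefore gives integers $0\le\rho<|i|$ and $0\le n\le2e/|i|$ such that
$$\wb:=\rb+\rho\ub+n\beta\tb\equiv\mb .$$
Here $n\beta<e/(4L^2)$. Hence $|\wb|\le|\rb|+k/4+k/4<|\mb|$. If $s_j>16L^2$, then
$A_j\wb\le4L^2+s_j/4+s_j/4<s_j$. If $s_j\le16L^2$, then $A_j\ub=0$, so $\beta A_j\tb$ is an
integer. It is at most $64L^5/e<1$, hence zero, and $A_j\wb=A_j\rb\le A_j\mb$. This
contradicts (\ref{EB2}).
\end{proof}

\begin{Lemma}\label{B5}
Let $\bb_L=\bigvee_{\ub\in U_L}A\ub$, with $\bb_L=0$ if $U_L=\emptyset$. Then
$|\bb_L|=O(\log L)$, with an absolute implied constant.
\end{Lemma}

\begin{proof}
Let $U_L\ne\emptyset$. We use dissociated sets, a standard tool of additive combinatorics.
Let $D\subseteq U_L$ be maximal with the property that its subset sums are pairwise
incongruent. Put $\delta=\sharp D\geq1$ and $M=\delta L$, and fix $\ub\in D$. Lemma
\ref{B4}, with $M$ in place of $L$, applies to $\ub$ and each subset sum $\tb$. For given
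$\beta$ and $i$, at most $\beta\,[G:\langle\ub\rangle]\le M^{15}$ classes satisfy
$\beta\tb\equiv i\ub$. Thus $2^\delta\le3(\delta L)^{43}$, and $\delta=O(\log L)$.

It remains to prove that $|\bb_L|\le4\delta$. Let $\gb$ be the sum of the letters in $D$,
and let $J=\{j\mid b_{Lj}>2A_j\gb\}$. For $j\in J$ choose $\ub_j\in U_L$ with
$A_j\ub_j=b_{Lj}$. By the maximality of $D$, the letter $\ub_j$ is congruent to a
combination $\zb_j$ of $D$ with coefficients $0,\pm1$. For $i,j\in J$ the number
$A_i\ub_j-A_i\zb_j$ is an integer, and $|A_i\zb_j|\le A_i\gb<1/2$. For $i=j$ this integer is
positive. So it equals $1$, and $A_j\ub_j>1/2$. For $i\ne j$ we then have $A_i\ub_j<1/2$,
and the integer is $0$.

The matrix $(A_i\zb_j)_{i,j\in J}$ has rank at most $\delta$. Divide its $j$-th column by
the diagonal entry $A_j\ub_j-1\neq0$. Since $|A\ub_j|=1$, the absolute values in each column
now add up to at most $2$. So the new matrix has at most $\delta$ nonzero eigenvalues, each
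of modulus at most $2$, and its trace is $\sharp J$. Hence $\sharp J\le2\delta$, and
$|\bb_L|\le\sharp J+2|\gb|\le4\delta$.
\end{proof}

As a consequence, rare letters contribute little to $\sv$. For $\mb\in\Fcal$ and $\nu\ge0$,
let $\mb^{(\nu)}$ be the part of $\mb$ formed by the letters whose multiplicity lies in
$[2^{-\nu-1}e,2^{-\nu}e)$. If there are $t$ of them, then Lemma \ref{A2}(iii) gives
$|\mb^{(\nu)}|^2\le2^{-\nu}e\,t\,|\mb^{(\nu)}|\le2^{2-\nu}e^2$. Thus, for all $\mb\in\Fcal$,
$$A\mb^{(\nu)}\le\fb_\nu:=2^{1-\nu/2}e\,\bb_{2^{\nu+1}} .$$
Call an index $j$ {\it $n$-good} if $s_j>0$ and $f_{\nu j}\le2^{-\nu/4}s_j$ for all
$\nu\ge n$. By Lemma \ref{B5},
\begin{equation}\label{EB4}
\sum_{j\ \text{not $n$-good}}s_j\ \le\ \sum_{\nu\ge n}2^{\nu/4}|\fb_\nu|\ \le\
\varepsilon_ne,
\end{equation}
where $\varepsilon_n$ depends only on $n$ and tends to $0$.

\begin{proof}[Proof of Proposition \ref{B3}]
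Assume that there is a sequence of counterexamples $(S,\sv)$ with $e\to\infty$. To avoid
passing repeatedly to subsequences, we fix a nonprincipal ultrafilter. Limits are taken
along it, and a statement is said to hold if it holds on a set belonging to it. A letter,
word or index now means a sequence of such objects, one for each counterexample, while a
{\it constant} does not vary. Bounded sequences of reals converge, and bounded sequences of
integers are constant. We write $x\asymp e$ if $x/e$ has a finite positive limit, and
$\wb\approx\wb'$ if $|\wb-\wb'|=o(e)$.

Call an index {\it good} if it is $n$-good for a constant $n$. Call $\mb\in\Fcal$ {\it
principal} if $T(\mb)$ contains a good index $j$. Since $|\sv|>N\ge e/16$, principal words
exist by (\ref{EB4}) and (\ref{EB1}). For such $\mb,j$ and every sufficiently big constant
$n$, the letters of multiplicity less than $2^{-n}e$ contribute at most
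$s_j\sum_{\nu\ge n}2^{-\nu/4}$ to $A_j\mb=s_j$. So some letter of $\mb$ has multiplicity
$\asymp e$, and by Lemma \ref{A2}(iii) the number of different letters of $\mb$ is bounded.
Let $\mb'$ be the part of $\mb$ formed by the letters of multiplicity $\asymp e$. Then
\begin{equation}\label{EB5}
\mb'\approx\mb,\qquad A_j\mb'=(1-o(1))s_j\quad\text{for good } j\in T(\mb).
\end{equation}
We put $\hat\mb=\lim\mb'/e$. This is a combination of the letters of $\mb'$ with constant
positive coefficients.

Call a letter {\it heavy} if it lies in $U_L$ for a constant $L$, and fix a heavy letter
$\ub_0$. By Lemma \ref{B4}, every heavy letter $\vb$ satisfies $\beta\vb\equiv i\ub_0$ with
constants $\beta\ge1$ and $i$. The orders of heavy letters tend to infinity, so
$\ell(\vb)=i/\beta$ is well defined and nonzero. For a finite set $U$ of heavy letters we
extend $\ell$ linearly to $\RR^U$. Every constant integer vector in $\ker\ell$ has a
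constant positive multiple congruent to $0$. Hence $\ker\ell$ contains a constant lattice
$\Lambda_U\subseteq\ZZ^U$ of full rank in $\ker\ell$, all of whose elements are congruent
to $0$.

In particular, two heavy letters $\ub,\vb$ on which $\ell$ has opposite signs satisfy
\begin{equation}\label{EB6}
\kappa\ub+\kappa'\vb\equiv0\quad\text{with constant integers }\kappa,\kappa'\ge1 .
\end{equation}
A principal word $\mb$ is reduced, so $\ell$ has the same sign on all letters of $\mb'$. We
call this the {\it sign} of $\mb$.

\medskip
{\bf Claim 1}: {\it If $\mb,\pb$ are principal words of the same sign and $j\in T(\mb)$ is
good, then $A_j\pb=(1-o(1))s_j$.}

\smallskip
Let $U\subseteq U_L$ be the set of letters of $\mb'+\pb'$, and let
$\theta=\ell(\hat\mb)/\ell(\hat\pb)>0$. Suppose that $\theta\le1$. The vector
$\zb=\hat\mb-\theta\hat\pb$ lies in $\ker\ell$. Given a constant $0<\eta<1/2$, simultaneous
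approximation provides a constant integer $Q\ge1$ and a constant $\zb'\in\Lambda_U$ with
$|\zb'-Q\zb|<\eta$. The positive entries of $\zb'$ are bounded and occur only at letters of
$\mb'$. So $\wb=\mb-\zb'$ is a word congruent to $\mb$, and $\wb\approx\theta\pb+e\zb$. If
$A_i\wb>A_i\mb$ for an index $i$, then $A_i\zb'\le-1$. Hence $A_i\zb<-1/(2Q)$ and
$$A_i\wb\le\theta A_i\pb-e/(2Q)+o(e)<s_i .$$
Now (\ref{EB2}) gives $j\in T(\wb)$, that is, $A_j\zb'=0$. By (\ref{EB3}) we get
$e|A_j\zb|\le\eta Ls_j$. As $\eta$ was arbitrary, $eA_j\zb=o(s_j)$. By (\ref{EB3}) also
$A_j(\mb'-\theta\pb'-e\zb)=o(s_j)$. Together with (\ref{EB5}) this yields
$\theta A_j\pb'=(1-o(1))s_j$. Since $A_j\pb'\le A_j\pb\le s_j$, the claim follows, and
moreover $\theta=1$. Interchanging $\mb$ and $\pb$ shows that $\theta>1$ cannot occur.

\medskip
Choose one principal word for each sign that occurs, and let $\gb$ be the sum of these one
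or two words. For a big constant $n$, apply (\ref{EB1}) and Claim 1 to an $n$-good index
which minimizes $A_j\gb/s_j$. With (\ref{EB4}) we obtain
$|\sv|\le(1+o(1))|\gb|+\varepsilon_ne$. Since $n$ is arbitrary and $|\gb|\le2e$,
\begin{equation}\label{EB7}
N<|\sv|\le|\gb|+o(e).
\end{equation}

\medskip
{\bf Case 1}: $\gb=\mb+\pb$, where $\mb$ and $\pb$ have opposite signs. Let $U$ be the set
of letters of $\mb'+\pb'$, and let $J$ be the support of $A(\mb'+\pb')$. For each $j\in J$,
the $j$-th coordinate of $A(\kappa\ub+\kappa'\vb)$ is a positive integer for one of the
relations (\ref{EB6}) within $U$. By (\ref{EB3}), the numbers $s_j/e$ with $j\in J$ are
therefore bounded below by a positive constant.

\medskip
{\bf Claim 2}: {\it Let $\rb\le\mb'$ and $\tb$ be words with $\rb\approx\theta\mb'$ and
$\tb\approx\theta'\pb'$ for constants $\theta,\theta'$. Then $\rb\not\equiv\tb$ in each of
the following situations:
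\begin{itemize}
\item[{\rm (a)}] $0\le\theta'<\theta$, and $A\tb$ is supported on $J$;
\item[{\rm (b)}] $\theta,\theta'\in(0,1)$, and $\tb\le\pb'$.
\end{itemize}
The same is true with $\mb$ and $\pb$ interchanged.}

\smallskip
Suppose that $\rb\equiv\tb$. In (a) put $\wb=\mb-\rb+\tb$. For $j\notin J$ we have
$A_j\wb=A_j\mb$, and for $j\in J$ we have $A_j\wb\le(1-\theta+\theta')s_j+o(e)<s_j$. By
(\ref{EB5}), $T(\mb)$ meets $J$, so this contradicts (\ref{EB2}). In (b), by (a) and
symmetry, only $\theta=\theta'$ has to be considered. Choose $\lambda>0$ with
$\ell(\hat\mb+\lambda\hat\pb)=0$, and a small constant $\eta>0$. Some element of $\Lambda_U$
lies at bounded distance from $\eta e(\hat\mb+\lambda\hat\pb)$. Write it as $\rb_1+\tb_1$,
separating the letters of $\mb'$ from those of $\pb'$. Then $\rb+\rb_1\equiv\tb-\tb_1$,
contrary to (a). This proves the claim.

\medskip
Since $U$ is finite, there are paths to $\mb'$ and to $\pb'$ which stay at bounded distance
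from the segments $[0,\mb']$ and $[0,\pb']$. Two such paths have only $o(e)$ classes in
common. Otherwise some common class would be $\asymp e$ steps away from the ends of both,
against Claim 2(b). If $\mb'$ had two different letters, Lemma \ref{A2}(ii) would give two
such paths to $\mb'$ whose classes agree only at the ends. Then
$N\ge2|\mb'|+|\pb'|-o(e)$, which contradicts (\ref{EB7}). The same applies to $\pb'$. Hence
$\mb'=k\ub$ and $\pb'=l\vb$ for letters $\ub,\vb$. By (\ref{EB7}), all but $o(e)$ gaps are
classes of subwords of $k\ub$ or of $l\vb$.

Let $\kappa,\kappa'$ be as in (\ref{EB6}), and consider the pairwise incongruent words
$\ub+\nu\vb$ with $l/3\le\nu\le2l/3$. Suppose that one of them is congruent to $\vb'$, where
$\vb'$ is zero or a letter. Then $A\vb'$ is supported on $J$, and
$\nu\vb\equiv\vb'+(\kappa-1)\ub+\kappa'\vb$, contrary to Claim 2(a). So all these words lie
in gaps. If $\ub+\nu\vb$ is congruent to a subword of $k\ub$, then so is $\nu\vb$, and this
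happens for only $o(e)$ values of $\nu$. Therefore some $\ub+\nu\vb$ is congruent to a
subword of $l\vb$. The letter $\ub$ itself is not congruent to such a subword, by Lemma
\ref{A2}(i). It follows that
$$\ub+\mu\vb\equiv0\quad\text{with}\quad1\le\mu\le2l/3 .$$
If $\mu\asymp e$, take $n=\lfloor\eta e\rfloor$ with a small constant $\eta>0$. Then
$(\kappa n-1)\ub\equiv(\mu-\kappa'n)\vb$, contrary to Claim 2(b). So $\mu=o(e)$. As
$(\kappa\mu-\kappa')\vb\equiv0$ and $\vb$ has order greater than $l$, we get
$\kappa'=\kappa\mu\ge\kappa$. By symmetry $\kappa\ge\kappa'$. Thus $\mu=1$ and
$\ub+\vb\equiv0$.

As in the proof of Lemma \ref{B2}, $A\ub$ now has at most two nonzero coordinates. Since
$d\ge3$, the subgroup $\langle\ub\rangle=\langle\vb\rangle$ is proper. It contains all but
$o(e)$ gaps, which contradicts Lemma \ref{B2}.

\medskip
{\bf Case 2}: $\gb=\mb$ is a single principal word. By (\ref{EB7}) and Lemma \ref{A2}(iii),
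$\mb=k\ub$ for a letter $\ub$, where $k\asymp e$. The number of gaps other than
$2\ub,\dots,k\ub$ is $N'=N-k+1=o(e)$. By Lemma \ref{B2}, $\ub$ generates $G$. So we may
assume that $A\ub=(a_1,\dots,a_d)$ with $0<a_1\le a_2\le\dots\le a_d$.

Put $E=e-k$. Every letter $\vb\ne\ub$ satisfies $\vb\equiv-\beta(\vb)\ub$ for a unique
integer $0<\beta(\vb)<E$, and exactly $N'$ integers in this range are not of the form
$\beta(\vb)$. We extend $\beta$ additively to words not containing $\ub$. Since
$A_1\vb+\beta(\vb)a_1$ is a positive integer,
\begin{equation}\label{EB8}
A_j\vb\le1-A_1\vb\le\beta(\vb)a_1\qquad(j\ge2).
\end{equation}

We show that $E=o(e)$. Otherwise $E\asymp e$, and so $E=\beta(\vb)+\beta(\vb')$ for some
letters $\vb,\vb'$. Then $\vb+\vb'\equiv k\ub$. As $k\ub$ is reduced and $k>2$, there is an
index $j$ with $ka_j+1\le A_j(\vb+\vb')<2$. Hence $a_1<1/k$. Consider the numbers
$\{-\nu a_2\}$ for $1\le\nu\le\min\{E-1,k/8\}$. If $\nu$ is the value of $\beta$ on a
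letter, then $\{-\nu a_2\}$ is the value of $A_2$ on this letter, and is less than $1/8$ by
(\ref{EB8}). So the mean of these numbers is at most $1/8+o(1)$. On the other hand,
$a_2\le1/2$ because $d\ge3$. The sequence splits into arithmetic progressions with
difference $-a_2$ and nonnegative terms, each starting at a value at least $1-a_2\ge1/2$. So
its mean is at least $1/4$, a contradiction.

If $\Fcal=\{\mb\}$, then $|\sv|=k\le N+1$ by (\ref{EB1}), contrary to our assumption. Let
$\pb$ be any other word in $\Fcal$. Write $\pb=\rho\ub+\tb$, where $\tb$ does not contain
$\ub$. By Lemma \ref{A2}(i), $\rho<k$. From $\pb\equiv k\ub$ we see that $\beta(\tb)$ is
congruent to $E+\rho$ modulo $e$. So either $\beta(\tb)=E+\rho$ or $\beta(\tb)>e$.

List the letters $\vb$ of $\tb$, with repetitions, in increasing order of
$A_1\vb/\beta(\vb)$. Let $\tb'$ be the shortest initial segment with $\beta(\tb')\ge E$.
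Then $\beta(\tb')=E+\rho'$ with $0\le\rho'<E$, and $\wb=\rho'\ub+\tb'$ is congruent to
$\pb$. By (\ref{EB8}),
$$A_j\wb\le3Ea_j<ka_j\le s_j\qquad(j\ge2).$$
If $\beta(\tb)>e$, then the chosen ordering gives $A_1\tb'\le(2E/e)A_1\tb$. Hence
$A_1\wb\le(E/k+2E/e)s_1<s_1$, and $\wb$ is a solution with $T(\wb)=\emptyset$. This is
impossible. So $\beta(\tb)=E+\rho$. Then $\wb\le\pb$, and $\wb=\pb$ by Lemma \ref{A2}(i).
Thus $\tb'=\tb$ and $T(\pb)=\{1\}$.

As this holds for all $\pb\in\Fcal\setminus\{\mb\}$, (\ref{EB1}) shows that $s_j=ka_j$ for
$j\ge2$. Further, $s_1-ka_1=A_1\pb-ka_1$ is an integer less than $|\tb|$. The proper initial
segments of $\tb$ of length at least two lie in different gaps, and their values under
$\beta$ are less than $E$. So $|\tb|-2\le N'$. Altogether
$$|\sv|\le k+|\tb|-1\le k+N'+1=N+2 .$$
This last contradiction proves the proposition, and with it Theorem \ref{B1}.
\end{proof}

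\begin{Remark}\label{B6}
The coordinates of the $\ab_i$ are multiples of $1/e$, and $c<e$. So fewer than $e^2$
coordinates are nonzero on some $\ab_i$, and up to cones there are only finitely many
simplicial semigroups of each multiplicity. By Theorem \ref{B1}, the Eisenbud-Goto
conjecture therefore has at most finitely many simplicial counterexamples up to cones. We do
not know of any. The limit argument above gives no value for $e_0$.
\end{Remark}

\end{document}
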